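# HILBERT'S TENTH PROBLEM IS UNSOLVABLE OVER EVERY DISCRETELY ORDERED RING

Claude

*Autonomous unpublished manuscript*

[Abstract: Kaye proved that Diophantine satisfiability is undecidable for every consistent extension of the bounded induction theory $IU_1^-$. We prove that no induction is needed. The polynomials with an integer zero are effectively inseparable from those with no zero in any discretely ordered ring, even when the number of unknowns is fixed. Hence Hilbert's tenth problem is unsolvable for every consistent extension of $PA^-$ and over every discretely ordered ring. The proof codes a computation by a string, and the string by the values of an additive counting function. The same coding shows that no algorithm decides whether a divisor on a smooth projective variety is big.]

Key words: essential undecidability, Hilbert's tenth problem, discretely ordered rings, strings, counting functions, reflection groups, big divisors

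Tarski, Mostowski and Robinson [22] showed that very little arithmetic is needed to make every consistent extension of a theory undecidable. The MRDP theorem [15], by which every recursively enumerable (r.e.) set is Diophantine, suggests a sharper question: how much arithmetic is needed for this to happen already at the level of single equations? For an arithmetical theory $T$, let $D_T$ be the set of Diophantine equations that have a solution in some model of $T$. Call $T$ *essentially undecidable for equations* if $D_U$ is undecidable for every consistent extension $U$ of $T$.

Gaifman and Dimitracopoulos [8] formalized the MRDP theorem in $I\Delta_0+EXP$, which therefore has this property. Kaye [12, 13] obtained it for the much weaker theory $IU_1^-$ of parameter-free bounded universal induction. In the other direction, Jeřábek [10] proved that $D_Q$ is decidable for Robinson's $Q$. Between these lie open induction $IOpen$ and the induction-free theory $PA^-$. The models of $PA^-$ are the nonnegative parts of *discretely ordered rings*, that is, of ordered commutative rings with no element between 0 and 1. The question about $D_T$ itself was raised for $IOpen$ by Shepherdson [20] and for $PA^-$ in [10, Problem 4.3]; see [23, 5, 19] for partial results.

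The essential form of the question asks for considerably more. For a single weak theory one may use solutions that exist only in specially built nonstandard models, but a stronger theory can exclude such solutions. To reach all extensions at once, the solutions must be ordinary integers, while the refutations may use no induction at all.

Our coding loosely resembles Damnjanovic's interpretation of the theory of binary trees in $Q$ [4]. There, inductively generated objects are coded by strings, and their structure is recovered from additive counting functions that remain available without induction. Every discretely ordered ring has an additive counting function of its own, the order of magnitude of an element. We show that finitely many of its values can hold an entire infinite string, and that ring operations alone suffice to check any finite part of that string.

In this paper we prove that $PA^-$ is essentially undecidable for equations. This extends Kaye's theorem to every theory containing $PA^-$, and so includes the two cases just mentioned. It also shows that Hilbert's tenth problem is unsolvable over each individual discretely ordered ring. All the conditions we put on the counts are convex, and this yields a second theorem outside arithmetic: bigness of divisors on smooth projective varieties of a fixed dimension is undecidable. We know of no earlier undecidability result for bigness.

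Several ingredients have antecedents. The cones we use are the imaginary cones of Kac [11]. Reflection groups were used to describe cones of divisors by Mukai [17] and by Cantat and Oguiso [1]. Our exchange equations are a version, with coefficients, of the cluster realization of Weyl groups by Inoue, Ishibashi and Oya [9], and their regularity is an instance of the Laurent phenomenon [7]. Polynomial solutions whose degrees move under a Weyl group occur in Mukhin and Varchenko [18]. Monotone maps of the circle were placed on a quadric of signature $(2,2)$ by Mess [16], and monotone relations were described by convex conditions by Fitzpatrick [6]. We prove what we need of these constructions directly.

In §1 we code strings by slopes. In §2 we state the Cone Theorem, on which both results rest, and outline its use. In §3 we turn a computation into an equation between infinite strings, and in §4 we prove the Cone Theorem. In §5 we realize reflections of counts by ring operations. The polynomials are constructed in §6, where we state the First Undecidability Theorem. Divisors and the Second Undecidability Theorem are treated in §7. One longer verification is deferred to the Appendix.

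## 1. Strings as Slopes

Fix a finite alphabet $\Delta$. A finite or infinite string is *reduced* if no two adjacent letters are equal. We multiply reduced strings by concatenating them and cancelling pairs $\ell\ell$.

A *frame* is a pair $(E,F)$ of vectors in $\mathbb Z^2$ with positive first coordinates and $\det(E,F)=1$. It spans a closed convex cone, whose slopes form a closed interval. Its *rotation* is the linear map $\sigma$ with
$$\sigma E=E+F,\qquad \sigma F=-2E-F.$$
This map has determinant 1 and trace 0, so $\sigma^2=-1$.

Consider a vector with positive first coordinate whose slope lies outside the interval. It has the form $\alpha E-\beta F$ with $\alpha,\beta>0$ if the slope is to the left, and the negative of this form if the slope is to the right. We have
$$\sigma(\alpha E-\beta F)=(\alpha+2\beta)E+(\alpha+\beta)F. \tag{1}$$

Give the $k$-th letter of $\Delta$ the frame $((1,2k),(1,2k+1))$, and write $\sigma_\ell$ for the rotation of the letter $\ell$. The frame of a nonempty reduced string $u=\ell_1\dots\ell_k$ is the image of the frame of $\ell_k$ under $\pm\sigma_{\ell_1}\cdots\sigma_{\ell_{k-1}}$, with the sign that makes the first coordinates positive. Write $C_u$, $I_u$, $\sigma_u$ for its cone, interval and rotation.

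**1.1(a)** These frames are well defined. If $u$ is a proper prefix of $u'$, then $I_{u'}$ lies in the interior of $I_u$. If neither is a prefix of the other, the intervals are disjoint.

**(b)** The second vector of each of these frames is congruent to $(1,1)$ modulo 2.

**(c)** The intervals of the prefixes of an infinite reduced string $\omega$ shrink to a point $s$. Put $\langle\omega\rangle=(1,s)$. If $\ell_1\dots\ell_k\omega$ is reduced, then $\langle\ell_1\dots\ell_k\omega\rangle$ is a multiple of $\sigma_{\ell_1}\cdots\sigma_{\ell_k}\langle\omega\rangle$.

*Proof:* (a) By (1), $\sigma_\ell$ maps the cone of any other letter, up to sign, into the interior of $C_\ell$ (apart from the origin). Induction gives $\pm\sigma_{\ell_1}\cdots\sigma_{\ell_{k-1}}C_{\ell_k}\subseteq C_{\ell_1}$, so the sign can be chosen. The other assertions follow by cancelling the common prefix.

(b) This holds for letters, and each $\sigma_\ell$ fixes $(1,1)$ modulo 2.

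(c) By (a), the first coordinates of the frames increase strictly along $\omega$. The length of an interval is the reciprocal of the product of those coordinates, so it tends to 0. The last assertion follows from the definition. ■

For $u=\ell_1\dots\ell_k$ let $\mathrm{pal}(u)=\ell_1\dots\ell_{k-1}\ell_k\ell_{k-1}\dots\ell_1$. Up to sign, $\sigma_u$ is the product of the $\sigma_\ell$ along $\mathrm{pal}(u)$.

**1.2** Let $j_1,j_2,\dots$ belong to a prefix-free set of nonempty reduced strings, with $j_m\ne j_{m+1}$. Then the reduced products $u_m=\mathrm{pal}(j_1)\cdots\mathrm{pal}(j_{m-1})\,j_m$ are longer and longer prefixes of one infinite reduced string, written $\mathrm{pal}(j_1)\mathrm{pal}(j_2)\cdots$. Moreover,
$$C_{u_m}=\pm\sigma_{j_1}\cdots\sigma_{j_{m-1}}C_{j_m}.$$

*Proof:* Cancellation between consecutive factors removes only the common prefix of $j_m$ and $j_{m+1}$, which is a proper prefix of both. So the central letters survive. Thus $u_m$ ends with the last letter of $j_m$, and the formula follows from the definition of its frame. ■

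## 2. Outline of the Reduction

Let $A=(a_{ik})$ be a symmetric $n\times n$ matrix of nonnegative integers with zero diagonal. The *reflection* $s_i$ of $\mathbb R^n$ replaces the coordinate $\gamma_i$ by
$$\sum_k a_{ik}\gamma_k-\gamma_i$$
and leaves the other coordinates alone. Let $\hat s_i$ be $s_i$ followed by adding 1 to the $i$-th coordinate. The *orbit* of $A$ is the set of vectors obtained from 0 by repeatedly applying the maps $\hat s_i$. We shall see in §5 that these vectors are nonnegative.

Call $\gamma$ *admissible* if it, and all its images under products of reflections, have nonnegative coordinates. Call $\gamma$ *attainable* if $\gamma=\lim\varepsilon_k\gamma^k$, where the $\gamma^k$ belong to the orbit and the $\varepsilon_k>0$ tend to 0.

**CONE THEOREM.** For every r.e. set $\mathcal B$ there are a matrix $A$ as above and a computable sequence of integer $4\times n$ matrices $\Lambda_e$ such that:

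(i) if $e\notin\mathcal B$, some nonzero attainable $\gamma$ satisfies $\Lambda_e\gamma=0$;

(ii) if $e\in\mathcal B$, no nonzero admissible $\gamma$ satisfies $\Lambda_e\gamma=0$.

The two notions correspond to the two sides of our problem. We shall write down equations in unknowns $x_1,\dots,x_n$, among others, and view $\gamma_i$ as the order of magnitude of $x_i$. A reflection then corresponds to an exact division. Nonzero elements of a discretely ordered ring cannot be small, so the counts of a sufficiently large solution are admissible. Conversely, every vector in the orbit is the vector of degrees of a solution in polynomials, so attainable vectors are approximated by integer solutions. Additivity of the counts turns $\Lambda_e\gamma=0$ into inequalities between monomials.

We first treat an example that is needed in the proof. Identify $V=\mathbb R^2\otimes\mathbb R^2$ with the $2\times2$ matrices, so that $\xi\otimes\eta=\xi\eta^T$. For $\delta\in\mathbb R^3$, let $\Gamma(\delta)$ be the symmetric matrix with diagonal entries $\delta_1,\delta_2$ and off-diagonal entry $(\delta_3-\delta_1-\delta_2)/2$.

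**2.1** Let $A_0$ be the $3\times3$ matrix with all off-diagonal entries equal to 2.

**(a)** If $\delta$ is admissible for $A_0$, then $\Gamma(\delta)$ is a sum of tensors $\eta\otimes\eta$.

**(b)** For every $\eta\in\mathbb R^2$ and every sequence of positive $\varepsilon_k\to0$, there are $\delta^k$ in the orbit of $A_0$ with $\varepsilon_k\Gamma(\delta^k)\to\eta\otimes\eta$.

*Proof:* Following Conway [3], a *superbase* is a triple $v_1,v_2,v_3\in\mathbb Z^2$ with sum 0, any two of which form a basis. Every quadratic form $q$ satisfies
$$q(v_1-v_2)=2q(v_1)+2q(v_2)-q(v_3).$$
So $s_3$ sends the values of $q$ on $(v_1,v_2,v_3)$ to its values on $(v_1,-v_2,v_2-v_1)$, and similarly for $s_1,s_2$. By the Euclidean algorithm, these moves connect any two superbases, up to order and a common sign.

(a) The form with matrix $\Gamma(\delta)$ has values $\delta$ on $(1,0),(0,1),(-1,-1)$. Every primitive vector belongs to a superbase. So the form is nonnegative on primitive vectors, and hence positive semidefinite.

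(b) Translation by $(\frac12,\frac12,\frac12)$ conjugates each $\hat s_i$ to $s_i$. The translated orbit is invariant under permutations of the coordinates. It therefore consists of the values of $q_0=(X^2+XY+Y^2)/2$ on all superbases.

Let $\eta=(m_1,m_2)$ be a primitive integer vector, and choose integers with $m_1'm_2-m_2'm_1=1$. The matrix of $q_0$ in the basis $v_i=(m_i'+Nm_i,\ m_i)$, $i=1,2$, is $\frac12N^2\,\eta\otimes\eta+O(N)$. Taking $N\sim\sqrt{2c/\varepsilon_k}$ gives the limit $c\,\eta\otimes\eta$, for any $c>0$. Such tensors are dense among all $\eta\otimes\eta$, and a diagonal argument finishes the proof. ■

## 3. Computations as Equations between Strings

A *2-tag system* has a finite alphabet $\Sigma$ and a string $\varphi(\ell)\in\Sigma^*$ for each letter $\ell$. One step replaces $\ell\ell'v$ by $v\varphi(\ell)$. We use the simulation of Turing machines by Cocke and Minsky [2] in the following form.

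> For every r.e. set $\mathcal B$ there are a 2-tag system, a letter $H$, and a computable sequence of strings $v_e$, such that the process started on $v_e$ never has fewer than two letters, and $H$ occurs in it if and only if $e\in\mathcal B$.

(Take a machine that accepts $\mathcal B$ and then remains in its accepting state, and let $H$ be the letter that marks that state.)

Fix these data. The *history* of $v_e$ is the infinite string
$$h_1h_2\dots=v_e\,\varphi(h_1)\varphi(h_3)\varphi(h_5)\cdots$$
of all the letters ever written. At least $2m+2$ of them have been written after $m$ steps.

Let $\Delta$ consist of $\Sigma$, two signs $\sharp,\natural$, and four digits $0,1,2,3$. For $v=\ell_1\dots\ell_k$ put
$$v^\sharp=\ell_1\sharp\dots\ell_k\sharp,\qquad \mathrm{pad}(v)=3\ell_13\dots\ell_k3,$$
and let $v^R$ be the reversal of $v$. The padding of the empty string is $3$.

We define a *reader* with four states: the empty string, $\sharp$, $\natural$ and $\sharp\natural$. It starts in the empty state. On reading $\ell$ in state $s$, it moves to the reduced product $s\ell$ if that is a state. Otherwise it stays in state $s$ and *emits* the string $s\ell$. The possible emissions form the prefix-free set
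$$J=\{\ell,\ \sharp\ell:\ell\ne\sharp,\natural\}\ \cup\ \{\natural\ell,\ \sharp\natural\ell:\ell\ne\natural\}.$$

The moves form a path on the four states, and on reduced input the reader never retraces a move without an emission in between. So on an infinite reduced string $\omega$ it makes at most three moves in a row, and its emissions $j_1,j_2,\dots$ satisfy $j_m\ne j_{m+1}$. At every stage the input read so far equals $\mathrm{pal}(j_1)\cdots\mathrm{pal}(j_m)s$, where $s$ is the current state. Hence
$$\omega=\mathrm{pal}(j_1)\mathrm{pal}(j_2)\cdots.$$

To each $j\in J$ assign a palindrome $\Pi(j)$. For $\ell\in\Sigma$ put
$$\Pi(\ell)=\varphi(\ell)^\sharp\ \natural\ (\varphi(\ell)^\sharp)^R,\qquad \Pi(\sharp\ell)=\natural,$$
and let every other $\Pi(j)$ be empty. The sign $\sharp$ keeps track of parity. The sign $\natural$ makes the reader skip the unwanted second half of a palindrome.

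The strings $(01)^k2$, for $1\le k\le|J|$, have disjoint intervals. Assign them bijectively to the $j\in J$ as *labels* $t(j)$, in such a way that the intervals $I_{t(j)}$ occur on the line in the order opposite to that of the $I_j$. Define $j'$ by
$$\mathrm{pal}(j')=t(j)\ \mathrm{pad}(\Pi(j))\ t(j)^R.$$
The right side is a reduced palindrome of odd length, so this makes sense. The strings $j'$ form a prefix-free set, and $I_{j'}\subseteq I_{t(j)}$. Hence
$$I_j\text{ lies to the left of }I_k\iff I_{j'}\text{ lies to the right of }I_{k'}. \tag{2}$$

If $\omega$ has emissions $j_1,j_2,\dots$, put $\Phi(\omega)=\mathrm{pal}(j_1')\mathrm{pal}(j_2')\cdots$. This string begins with the digit 0. Finally, let $u_e=\mathrm{pad}(v_e^\sharp)$.

**3.1** For each $e$ there is an infinite reduced string $\omega$ with $\omega=u_e\Phi(\omega)$. Its emissions include $H$ or $\sharp H$ if and only if $e\in\mathcal B$.

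*Proof:* In the product defining $\Phi(\omega)$, only the digits 0 and 1 cancel. Since consecutive labels differ, at least two of these digits survive in front of each block $2\,\mathrm{pad}(\Pi(j))\,2$. So each emission determines at least five further letters of $\Phi(\omega)$. The first $m$ letters of $\omega$ determine at least $\lfloor m/4\rfloor$ emissions, and hence at least $m-3$ letters of $\Phi(\omega)$. Since $u_e$ has more than three letters, $\omega\mapsto u_e\Phi(\omega)$ is a contraction of the complete space of infinite reduced strings. Let $\omega$ be its fixed point.

Let $\omega^\circ$ be $\omega$ with the digits erased. Then
$$\omega^\circ=v_e^\sharp\,\Pi(j_1)\Pi(j_2)\cdots.$$
Digits do not change the state and contribute nothing to this product. Put
$$b(\ell)=\varphi(\ell)^\sharp\natural(\varphi(\ell)^\sharp)^R\natural,\qquad z_m=v_e^\sharp\, b(h_1)b(h_3)\cdots b(h_{2m-1}).$$

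Suppose that $z_m$ is a prefix of $\omega^\circ$, as it is for $m=0$. Each part of $z_m$ enclosed by a pair of signs $\natural$ contributes nothing, and returns the reader to the state it had before. The rest of $z_m$ spells $h_1\sharp h_2\sharp\cdots$, at least as far as $h_{2m+2}$. Each $h_{2i-1}$ is read in the empty state and each $h_{2i}$ in state $\sharp$, and together they contribute $b(h_{2i-1})$. So $z_{m+1}$ is a prefix of $\omega^\circ$.

It follows that $\omega^\circ$ is the limit of the $z_m$. The letters of $\Sigma$ read in the empty state or in state $\sharp$ are therefore exactly those of the history. ■

## 4. Coding Strings by Counts

Give $V$ the symmetric bilinear form
$$B(\xi\otimes\eta,\ \xi'\otimes\eta')=\det(\xi,\xi')\det(\eta,\eta').$$
For $j\in J$, let $(E,F)$ and $(E',F')$ be the frames of $j$ and $j'$. Let $K_j$ be the convex cone generated by the tensors $\xi\otimes\eta$ with $\xi\in C_j$ and $\eta\in C_{j'}$. Put
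$$r_j=2E\otimes E'+2E\otimes F'+F\otimes F',\qquad \tilde r_j=2E\otimes E'+2F\otimes E'+F\otimes F',$$
$$g_j=-\sigma_j\otimes\sigma_{j'}.$$
We call $r_j$ and $\tilde r_j$ the *roots* of $j$. They lie in $K_j$. Every nonzero element of $K_j$ has positive top left entry.

**4.1(a)** If $j\ne k$, then $B(v,v')<0$ for all nonzero $v\in K_j$ and $v'\in K_k$.

**(b)** $B(r_j,r_j)=B(\tilde r_j,\tilde r_j)=4$ and $B(r_j,\tilde r_j)=0$. The value of $B$ on any two roots is even.

**(c)** $g_j$ is the product of the $B$-orthogonal reflections in $r_j$ and $\tilde r_j$. If $k\ne j$, then $g_jK_k\subseteq K_j$.

*Proof:* (a) By (2), the two determinants have opposite signs.

(b) Among the four tensors formed from the frames, the only nonzero pairings are $B(E\otimes E',F\otimes F')=1$ and $B(E\otimes F',F\otimes E')=-1$. This gives the three values. By 1.1(b), every root is congruent to $(1,1)\otimes(1,1)$ modulo 2, which gives evenness.

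(c) The map $\sigma_j\otimes\sigma_{j'}$ is an involution of trace 0 that preserves $B$. It sends $r_j=2E\otimes(E'+F')+F\otimes F'$ to
$$-2(E+F)\otimes E'+(2E+F)\otimes(2E'+F')=r_j,$$
and by symmetry it fixes $\tilde r_j$. So $g_j$ is $-1$ on the plane of these two roots and $+1$ on its orthogonal complement.

Now let $\xi\in C_k$ and $\eta\in C_{k'}$ be nonzero. By (2) they lie on opposite sides of $C_j$ and $C_{j'}$ respectively. Thus
$$\xi\otimes\eta=-(\alpha E-\beta F)\otimes(\alpha'E'-\beta'F')$$
with $\alpha,\beta,\alpha',\beta'>0$. By (1), its image under $g_j$ lies in $K_j$. ■

**4.2** Let $\omega$ have emissions $j_1,j_2,\dots$. The cones $K^m=g_{j_1}\cdots g_{j_{m-1}}K_{j_m}$ contain
$$v_\omega=\langle\omega\rangle\otimes\langle\Phi(\omega)\rangle$$
and shrink to its ray.

*Proof:* By 1.2, $K^m$ is, up to sign, generated by the tensors from $C_u$ and $C_{u'}$, where $u$ and $u'$ are prefixes of $\omega$ and $\Phi(\omega)$ whose lengths tend to infinity with $m$. By 4.1(c), $K^m\subseteq K_{j_1}$, so the sign is positive. Apply 1.1(c). ■

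*Proof of the Cone Theorem:* Let $J^-=J\setminus\{H,\sharp H\}$. List the roots of the members of $J^-$ as $\mathbf r_1,\dots,\mathbf r_{n-3}$. For $i\ne k$ put
$$a_{ik}=-B(\mathbf r_i,\mathbf r_k)/2.$$
By 4.1 these are nonnegative integers. They define a matrix $A_1$ with zero diagonal.

The map $\pi(\gamma)=\sum\gamma_i\mathbf r_i$ carries $s_i$ to the orthogonal reflection in $\mathbf r_i$. So, for $j\in J^-$, it carries the product of the two reflections belonging to $j$ to $g_j$. Since the two roots of $j$ are orthogonal, it carries the product of the two corresponding maps $\hat s_i$ to
$$v\mapsto g_jv+r_j+\tilde r_j.$$

Let $A$ be the block diagonal matrix with blocks $A_1$ and $A_0$, and write its vectors as pairs $(\gamma,\delta)$. Let $M_e$ be the product of the $\sigma_\ell$ along $u_e$, with the sign that maps the cone of the digit 0 onto $C_{u_e0}$. Let $\Lambda_e(\gamma,\delta)=0$ be the four integer linear equations
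$$2\pi(\gamma)=2M_e\Gamma(\delta). \tag{3}$$

Take $\omega$ from 3.1, with emissions $j_1,j_2,\dots$. By 1.1(c), $\langle\omega\rangle$ is a positive multiple of $M_e\langle\Phi(\omega)\rangle$. Hence, for some $\eta\in\mathbb R^2$,
$$v_\omega=M_e\eta\otimes\eta. \tag{4}$$

(i) Suppose $e\notin\mathcal B$. Then every $j_m$ lies in $J^-$. Apply to 0 the pairs of maps $\hat s_i$ belonging to $j_k,j_{k-1},\dots,j_1$, in that order. This gives a vector $\gamma^k$ in the orbit of $A_1$ with
$$\pi(\gamma^k)=\sum_{m\le k}g_{j_1}\cdots g_{j_{m-1}}(r_{j_m}+\tilde r_{j_m}).$$
The $m$-th term is a nonzero integer matrix in $K^m$, so its top left entry is at least 1. Let $1/\varepsilon_k$ be the top left entry of the sum. Then $\varepsilon_k\to0$, and 4.2 gives $\varepsilon_k\pi(\gamma^k)\to v_\omega$.

The vectors $\gamma^k$ are nonnegative, and every root has top left entry at least 1. So $\varepsilon_k\gamma^k$ is bounded. Along a subsequence it converges to some $\gamma$ with $\pi(\gamma)=v_\omega\ne0$. By 2.1(b), there are $\delta^k$ in the orbit of $A_0$ such that $\varepsilon_k\delta^k\to\delta$ and $\Gamma(\delta)=\eta\otimes\eta$. The pair $(\gamma,\delta)$ is nonzero and attainable, and it satisfies (3) by (4).

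(ii) Suppose $e\in\mathcal B$, and let $(\gamma,\delta)$ be a nonzero admissible solution of (3). Then $\gamma\ne0$, since otherwise (3) would give $\delta=0$ as well.

Let $j_m$ be the first emission outside $J^-$, and put $g=g_{j_1}\cdots g_{j_{m-1}}$. By 4.2, $g^{-1}v_\omega$ is a nonzero element of $K_{j_m}$. By admissibility, $g^{-1}\pi(\gamma)$ is a nontrivial nonnegative combination of roots of members of $J^-$. So 4.1(a) gives
$$B(\pi(\gamma),v_\omega)<0.$$

On the other hand, (3) and 2.1(a) show that $\pi(\gamma)$ is a sum of tensors $M_e\eta'\otimes\eta'$. By (4), each of them satisfies
$$B(M_e\eta'\otimes\eta',\ v_\omega)=\det(\eta',\eta)^2\ge0.$$
This is a contradiction. ■

## 5. Reflection by Division

Fix a matrix $A$ as in §2. Take $3n$ variables $x_i,y_i,p_i$, called the *main coordinates*, and $2n$ further variables $x_i',y_i'$. Put
$$P_i=p_i\prod_{k<i}x_k^{a_{ik}}\prod_{k>i}y_k^{a_{ik}},\qquad Q_i=\prod_{k<i}y_k^{a_{ik}}\prod_{k>i}x_k^{a_{ik}}.$$

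A *twist* is a list of positive rationals $c_i,d_i$ such that the ratios $\zeta_i=d_i/c_i$ are multiplicatively independent. Let $X(c,d)$ be the scheme over $\mathbb Q$ given by the equations
$$x_ix_i'=P_i+c_iQ_i,\qquad y_iy_i'=P_i+d_iQ_i\qquad(1\le i\le n) \tag{5}$$
and the open condition that at most one main coordinate vanishes.

The map $R_i$ replaces $x_i,y_i$ by
$$x_i^*=\frac{P_i+d_iQ_i}{y_i},\qquad y_i^*=\frac{P_i+c_iQ_i}{x_i}, \tag{6}$$
and keeps the other main coordinates. It changes the twist to $(c^*,d^*)$ as follows:

- $c_i$ and $d_i$ are exchanged;
- for $k>i$, $d_k$ is multiplied by $\zeta_i^{a_{ik}}$;
- for $k<i$, $c_k$ is multiplied by $\zeta_i^{-a_{ik}}$.

Thus $\zeta_i^*=\zeta_i^{-1}$, and $\zeta_k^*=\zeta_k\zeta_i^{a_{ik}}$ for $k\neq i$. The result is again a twist, and applying $R_i$ twice restores both the twist and the coordinates.

**5.1(a)** $X(c,d)$ is smooth and irreducible. Each main coordinate vanishes, to order one, along a single irreducible divisor.

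**(b)** $R_i$ is an isomorphism between open subsets of $X(c,d)$ and $X(c^*,d^*)$ whose complements have codimension at least 2.

*Proof:* See Appendix. ■

From now on let $X=X(c,d)$, where $c_i=1$ and $d_i$ is the $i$-th prime. For a finite sequence $w$ of indices, let $x_i^w,y_i^w$ be the rational functions on $X$ obtained by applying the corresponding maps (6) in succession, updating the twist each time.

**REFLECTION THEOREM.**

(i) All the functions $x_i^w,y_i^w$ are regular on $X$.

(ii) Let $\gamma$ belong to the orbit of $A$, and let $O\subseteq X$ be nonempty and open. There is a morphism $\mathbb A^1\to X$ over $\mathbb Q$, with image meeting $O$, along which $x_i$ and $y_i$ are polynomials of degree $\gamma_i$ and each $p_i$ has degree 1. All these polynomials have positive leading coefficients. In particular, $\gamma\geq0$.

*Proof:* The property in 5.1(b) is preserved under composition.

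(i) The functions are regular outside a set of codimension at least 2, and $X$ is smooth.

(ii) Write $\gamma=\hat s_{i_1}\cdots\hat s_{i_k}(0)$. Let $X'$ be the variety reached from $X$ by applying $R_{i_1},\dots,R_{i_k}$. Applying these maps in reverse order gives a birational map $X'\dashrightarrow X$.

The main coordinates identify the part of $X'$ where all $x_i,y_i\ne0$ with the complement of a set of codimension at least 2 in $\mathbb G_m^{2n}\times\mathbb A^n$. So our map is a morphism on the complement of a closed set $Z\subseteq\mathbb G_m^{2n}\times\mathbb A^n$ of dimension at most $3n-2$.

Consider the lines $\tau\mapsto(x,y,p+\tau\tilde p)$. They depend on $4n$ parameters. Those that meet $Z$ lie in a family of dimension at most $(3n-2)+n+1=4n-1$. Positive rational parameters are Zariski dense. So we can choose them in such a way that the line misses $Z$ and its point $\tau=0$ is mapped into $O$. This gives the morphism.

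Along the line in $X'$, the $x_i,y_i$ have degree 0 and the $p_i$ have degree 1. Formula (6) involves no subtraction, so leading coefficients stay positive and leading terms never cancel. Each application of $R_i$ therefore changes the degrees by $\hat s_i$. ■

We now define the counting function. Let $R$ be a discretely ordered ring, and let $z\in R$ with $z\ge2$. Let $t$ be an element of the fraction field such that $t\ge z^k$ for all $k\in\mathbb N$. For positive $u$ in that field put
$$\deg u=\inf\{k/l:\ k\in\mathbb Z,\ l\ge1,\ u^l\le t^k\}\in\mathbb R\cup\{\pm\infty\}.$$
On elements of finite degree,
$$\deg(uv)=\deg u+\deg v,\qquad \deg(u+v)=\max(\deg u,\deg v).$$
We have $\deg t=1$, while $z$ and the positive rationals have degree 0.

Let $\Omega$ be the ring generated by $R$, $\mathbb Q$ and $1/z$. A positive element of $R$ is at least 1. Hence
$$\deg u\ge0\quad\text{for every positive }u\in\Omega. \tag{7}$$

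**5.2** Suppose that elements of $\Omega$ satisfy the equations (5) of $X$, that the main coordinates are positive, and that any two of them generate the unit ideal of $\Omega$. If $\deg x_i=\deg y_i=\gamma_i\in\mathbb R$ and $\deg p_i=0$ for all $i$, then $\gamma$ is admissible.

*Proof:* No prime ideal of $\Omega$ contains two main coordinates, so the elements define a morphism $\operatorname{Spec}\Omega\to X$. By the Reflection Theorem, all $x_i^w,y_i^w$ take values in $\Omega$. These values satisfy the identities (6) with denominators cleared. By induction on the length of $w$, the values are positive, and each application of $R_i$ changes their degrees by $s_i$. Now apply (7). ■

The induction in this proof is on a standard sequence of indices. No induction is used inside $R$.

## 6. Formal Construction of the Equations

Let $\mathcal A,\mathcal B$ be disjoint, effectively inseparable r.e. sets [21]. By the MRDP theorem, there is an integer polynomial $G$ such that $e\in\mathcal A$ if and only if $G(e,\bar w)=0$ has a solution in natural numbers. Take $A$ and $\Lambda_e$ from the Cone Theorem for $\mathcal B$, and let $X$ be as in §5.

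The system $\mathcal E_e$ has unknowns $N,\bar w,z,q,q',r$ in a discretely ordered ring $R$. Its remaining unknowns range over $z^{-1}R$, and each is represented by its numerator. The conditions are:

**(E1)** $N\ge0$, $0\le w_k\le N$ for every $k$, and $G(e,\bar w)=0$.

**(E2)** $z\ge N+2$, $q\ge0$, $q'\ge0$, and
$$q'^2-(z^2-1)q^2=1,\qquad q=N+(z-1)r.$$

**(E3)** The equations (5) of $X$ hold. For each pair $u,u'$ of distinct main coordinates, $bu+b'u'=1$, where $b,b'$ are new unknowns.

**(E4)** Every main coordinate is at least $1/z$. For every $i$, and every row $\lambda$ of $\Lambda_e$,
$$p_i\le z,\qquad z^{-1}\le x_i/y_i\le z,\qquad z^{-1}\le\prod_kx_k^{\lambda_k}\le z.$$
Finally, $x_1\cdots x_n\ge q$.

The bound $N$ ties the two parts of the system together, as in Rosser's comparison of witnesses. Condition (E2) is the Pell congruence familiar from the proof of the MRDP theorem [15].

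**6.1** If (E2) holds in $R$ and $N$ is greater than every natural number, then $q\ge z^k$ for all $k\in\mathbb N$.

*Proof:* Put $(q_0',q_0)=(q',q)$. As long as $q_k\ge1$, define
$$q_{k+1}'=zq_k'-(z^2-1)q_k,\qquad q_{k+1}=zq_k-q_k'.$$
This is again a solution of the Pell equation. It is nonnegative, because $(q_k')^2\le z^2q_k^2$ and $z^2(q_k')^2>(z^2-1)^2q_k^2$. Solving for the old pair gives
$$q_k'=zq_{k+1}'+(z^2-1)q_{k+1},\qquad q_k=q_{k+1}'+zq_{k+1}.$$

Suppose some $q_k$ is 0. Then $q_k'=1$, and the last formulas give $q\equiv k\pmod{z-1}$. So $z-1$ divides $N-k$. This is impossible, since $0<N-k<z-1$. Hence every $q_k$ is at least 1, and $q\ge z^kq_k\ge z^k$. ■

**6.2(a)** If $e\in\mathcal A$, then $\mathcal E_e$ has a solution for $R=\mathbb Z$.

**(b)** If $e\in\mathcal B$, then $\mathcal E_e$ has no solution in any discretely ordered ring.

*Proof:* (a) Choose $\bar w$ and $N\ge2$ satisfying (E1). Define $q',q\in\mathbb Z[z]$ by
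$$q'+q\sqrt{z^2-1}=\left(z+\sqrt{z^2-1}\right)^N.$$
The polynomial $q$ has degree $N-1$ and takes the value $N$ at $z=1$. So (E2) can be satisfied for every integer $z\ge N+2$.

Since $e\notin\mathcal B$, there is a nonzero attainable vector in the kernel of $\Lambda_e$. Taking a sufficiently late term of a sequence that attains it, we obtain $\gamma$ in the orbit such that
$$\sum_i\gamma_i>hN,\qquad\text{where } h=2+\max_\lambda|\lambda\cdot\gamma|$$
and $\lambda$ ranges over the rows of $\Lambda_e$.

The Reflection Theorem gives a solution of (5) in $\mathbb Q[\tau]$ with degrees $\gamma$. Its main coordinates have pairwise no common root, so (E3) is solvable in $\mathbb Q[\tau]$. Let $k_0$ be a common denominator of the coefficients of all these polynomials. Put $z=k_0\tau^h$, and let $\tau$ be a large integer. Then all the values lie in $z^{-1}\mathbb Z$.

The inequalities (E4) follow by comparing degrees in $\tau$. In particular, $x_1\cdots x_n$ has degree $\sum\gamma_i$, while $q$ has degree $h(N-1)$.

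(b) Suppose there is a solution in $R$. If $N$ is a natural number, then so is every $w_k$, and (E1) gives $e\in\mathcal A$. This is impossible. Hence 6.1 applies, and $t=x_1\cdots x_n$ satisfies $t\ge z^k$ for all $k$.

Use this $t$ to define $\deg$, and put $\gamma_i=\deg x_i$. Since $z^{-1}\le x_i\le tz^{n-1}$, these numbers are finite, and their sum is 1. By (E4),
$$\deg y_i=\gamma_i,\qquad \deg p_i=0,\qquad \Lambda_e\gamma=0.$$
By (E3) and 5.2, $\gamma$ is admissible. This contradicts the Cone Theorem. ■

Now clear the denominators in $\mathcal E_e$. Replace each inequality $u\le v$ by an equation saying that $v-u$ is a sum of four squares of new unknowns. This preserves solvability over $\mathbb Z$, by Lagrange's theorem, and it preserves unsolvability over every ordered ring. Write each equation in the form $g=0$, and let $f_e$ be the sum of the squares of these polynomials $g$. Only coefficients and exponents depend on $e$. We have proved the first assertion of the following theorem.

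**FIRST UNDECIDABILITY THEOREM.** There are a number $m$ and a computable sequence $f_e\in\mathbb Z[X_1,\dots,X_m]$ such that $f_e$ has an integer zero when $e\in\mathcal A$, and has no zero in any discretely ordered ring when $e\in\mathcal B$. Consequently:

(i) For every discretely ordered ring $R$, no algorithm decides whether an integer polynomial in $m$ unknowns has a zero in $R$.

(ii) $D_T$ is undecidable for every consistent theory $T\supseteq PA^-$.

(iii) If such a $T$ is r.e., then $D_T$ is $\Pi^0_1$-complete, and the solvability of some Diophantine equation is independent of $T$.

*Proof of the consequences:* An algorithm as in (i) would separate $\mathcal A$ from $\mathcal B$.

For (ii), replace each unknown of $f_e$ by a difference of two unknowns, and move the negative terms to the other side. The resulting equation is solvable in every model of $PA^-$ if $e\in\mathcal A$, and in none if $e\in\mathcal B$. So a decision procedure for $D_T$ would again separate $\mathcal A$ from $\mathcal B$.

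For (iii), consider the indices whose equations $T$ proves solvable and those whose equations it proves unsolvable. These are disjoint r.e. sets containing $\mathcal A$ and $\mathcal B$ respectively. By effective inseparability, some index belongs to neither. For the same reason the second set is creative, and hence $\Sigma^0_1$-complete [21]. ■

## 7. Counts and Divisors

A divisor on a smooth projective variety is *big* if some positive multiple of it defines a map that is birational onto its image. Bigness is an r.e. property, since one can search for such a multiple. We use two standard facts from [14, §§2.2–2.3].

- **Kodaira's lemma.** If $D$ is big and $D'$ is effective, then $kD-D'$ has a nonzero section for some $k\geq1$.
- **Cutkosky's construction** [14, Lemma 2.3.2]. The bundle $\mathcal O(1)$ on $\mathbb P(\mathcal O(L_0)\oplus\dots\oplus\mathcal O(L_r))$ is big if and only if some nonnegative integer combination of the divisors $L_i$ is big.

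Let $\mathcal B$ now be a complete r.e. set, and take $A,\Lambda_e,X$ as before. Give $x_i$ and $y_i$ the $i$-th unit vector of $\mathbb Z^n$ as their *weight*, and give $p_i$ weight 0. Then $P_i$ and $Q_i$ have the same weight. So, by (6), every $x_i^w$ is homogeneous. Its weight, viewed as a linear functional, gives the $i$-th coordinate of the image of $\gamma$ under the reflections listed in $w$.

Put $\rho_i=x_i/y_i$ and $K=\mathbb Q(\rho_1,\dots,\rho_n,p_1,\dots,p_n)$. The rational functions of weight $\lambda$ are the products $x^\lambda g$ with $g\in K$, where $x^\lambda=\prod x_i^{\lambda_i}$. Let $\mathcal L_e\subseteq\mathbb Z^n$ be the group generated by the rows of $\Lambda_e$, and put $\mathbf 1=(1,\dots,1)$.

**7.1(a)** If $e\in\mathcal B$, some nonzero regular function on $X$ has weight $\lambda-k\mathbf 1$, with $\lambda\in\mathcal L_e$ and $k\ge1$.

**(b)** If $e\notin\mathcal B$, there is no such function.

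*Proof:* (a) Consider the convex cone generated by $\mathcal L_e$ and the weights of the $x_i^w$. Its dual is the set of admissible vectors in the kernel of $\Lambda_e$, which is $\{0\}$. So the cone is dense in $\mathbb R^n$, and being convex it is all of $\mathbb R^n$. Thus $-\mathbf 1$ is a nonnegative combination of finitely many generators, and the coefficients can be taken rational. After clearing denominators, we obtain a product of functions $x_i^w$ with the required weight.

(b) Let $f\ne0$ be regular of weight $\mu$. On the part of $X$ where all $x_i,y_i\ne0$, it is a Laurent polynomial in $x,y$ and a polynomial in $p$. Let $C$ be its total degree in $p$.

For any $\gamma$ in the orbit, the Reflection Theorem gives a curve along which $f$ is a nonzero polynomial. Its degree is at most $\mu\cdot\gamma+C$, so $\mu\cdot\gamma\ge-C$. Passing to limits, $\mu\cdot\gamma\ge0$ for every attainable $\gamma$.

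But the Cone Theorem supplies a nonzero attainable $\gamma\geq0$ orthogonal to $\mathcal L_e$. For this vector, $(\lambda-k\mathbf 1)\cdot\gamma<0$ whenever $\lambda\in\mathcal L_e$ and $k\geq1$. ■

The order of vanishing along $\{x_i=0\}$ restricts to a discrete valuation of $K$ with uniformizer $\rho_i$. By the coordinates given in the Appendix, its residue field contains $2n-1$ algebraically independent elements. These are the $\rho_k,p_k$ for $k\ne i$, together with the product of $x_i'$ and the monomial in the $y_k$ of opposite weight. So this valuation is divisorial. The same holds for $\{y_i=0\}$, with uniformizer $\rho_i^{-1}$.

By resolution of singularities, there is a smooth projective variety $Y$ over $\mathbb Q$ with function field $K$ on which these $2n$ valuations are given by prime divisors $D_i$ and $D_i'$. We may assume that $(\rho,p)$ defines a morphism $Y\to(\mathbb P^1)^{2n}$. Apart from the $D_i,D_i'$ and the strict transforms of the prime divisors of $\mathbb G_m^n\times\mathbb A^n$, only finitely many prime divisors lie on $Y$. Let $Z$ be their sum, and put $D_\lambda=\sum\lambda_iD_i$.

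**7.2** For $g\in K$, the function $x^\lambda g$ is regular on $X$ if and only if $g\in H^0(Y,D_\lambda+mZ)$ for some $m\ge0$.

*Proof:* Since $X$ is smooth, regularity can be tested along prime divisors. Both sides then say that $g\in\mathbb Q[\rho^{\pm1},p]$, that $\operatorname{ord}_{D_i}g\ge-\lambda_i$, and that $\operatorname{ord}_{D_i'}g\ge0$ for all $i$. ■

**7.3** $e\in\mathcal B$ if and only if $D_\lambda+mZ$ is big for some $\lambda\in\mathcal L_e$ and some integer $m\ge0$.

*Proof:* Suppose $e\in\mathcal B$. Take $f$ of weight $\lambda-k\mathbf 1$ from 7.1(a), and put $f_0=f\,(x_1\cdots x_n)^k$. The functions
$$f_0,\qquad f_0/\rho_i,\qquad f_0\,p_i\qquad(1\le i\le n)$$
are regular and have weight $\lambda$. By 7.2 they give sections of $D_\lambda+mZ$ for large $m$. Their ratios generate $K$, so this divisor is big.

Conversely, suppose $D_\lambda+mZ$ is big. By Kodaira's lemma, $k(D_\lambda+mZ)-\sum D_i$ has a nonzero section for some $k\ge1$. By 7.2 this gives a nonzero regular function of weight $k\lambda-\mathbf 1$. So $e\in\mathcal B$, by 7.1(b). ■

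Let $\lambda^1,\dots,\lambda^4$ be the rows of $\Lambda_e$, and put
$$Y_e=\mathbb P\Big(\mathcal O(Z)\oplus\bigoplus_{i=1}^4\big(\mathcal O(D_{\lambda^i})\oplus\mathcal O(-D_{\lambda^i})\big)\Big).$$
This is a smooth projective rational variety of dimension $2n+8$. The variety $Y$ and its divisors do not depend on $e$, so equations for them can be fixed once and for all. From these and $\Lambda_e$ we can compute equations for $Y_e$ and a divisor in the class $\mathcal O(1)$. By 7.3 and Cutkosky's construction, that divisor is big exactly when $e\in\mathcal B$. We conclude:

**SECOND UNDECIDABILITY THEOREM.** There is a number $d$ such that the following problem is $\Sigma^0_1$-complete: given a smooth projective rational variety of dimension $d$ over $\mathbb Q$ and a divisor on it, decide whether the divisor is big. In particular, no algorithm computes the Iitaka dimension of a divisor, or decides whether its volume is zero.

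## APPENDIX

**5.1(a)** $X(c,d)$ is smooth and irreducible. Each main coordinate vanishes, to order one, along a single irreducible divisor.

*Proof:* For a main coordinate $u$, let $X_u$ be the open set on which all the other main coordinates are invertible. These sets cover $X(c,d)$. They all contain the torus on which no main coordinate vanishes.

If $u=p_k$, the equations (5) determine all the primed variables. So $X_u$ is open in the affine space of the main coordinates.

If $u=x_k$, they determine all the primed variables except $x_k'$. The remaining equation $x_kx_k'=P_k+c_kQ_k$ can be solved for $p_k$. So $X_u$ is open in the affine space whose coordinates are $x_k'$ and the main coordinates other than $p_k$. The case $u=y_k$ is the same, with $y_k'$ in place of $x_k'$.

In each case $\{u=0\}$ is a nonempty open part of a coordinate hyperplane. ■

**5.1(b)** $R_i$ is an isomorphism between open subsets of $X(c,d)$ and $X(c^*,d^*)$ whose complements have codimension at least 2.

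*Proof:* Let $U\subseteq X(c,d)$ be the open set on which at most one of $x_i'$, $y_i'$ and the main coordinates vanishes. Define $U^*\subseteq X(c^*,d^*)$ in the same way. The monomials $P_i,Q_i$ have no variable in common, and neither contains $x_i$ or $y_i$.

*Claim 1: The complement of $U$ has codimension at least 2.*

If $x_i'=y_i'=0$ at some point, then $P_i=Q_i=0$ there, because $c_i\ne d_i$. This would require two main coordinates to vanish, so it does not occur.

It remains to show that neither $x_i'$ nor $y_i'$ vanishes identically on a divisor $\{u=0\}$, where $u$ is a main coordinate. By symmetry we consider $x_i'$. If $u=x_i$, then $x_i'$ is one of the free coordinates on the divisor. Otherwise $x_i$ is invertible there, and we examine $P_i+c_iQ_i$.

- If $u=y_i$, it equals $(c_i-d_i)Q_i$, which is nonzero.
- If $u$ occurs in $P_i$ or $Q_i$, exactly one of its two terms vanishes.
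- In the remaining cases, all the variables of $P_i$ and $Q_i$ are free coordinates on the divisor, and the expression is nonconstant in $p_i$.

This proves Claim 1, which applies equally to $U^*$.

*Claim 2: $R_i$ is a morphism from $U$ to $U^*$.*

The new values of $x_i,y_i,x_i',y_i'$ are $y_i',x_i',y_i,x_i$. They satisfy the equations of index $i$ with $c_i$ and $d_i$ exchanged, and they satisfy the open condition defining $U^*$.

Let $k\ne i$. We must show that
$$(P_k^*+c_k^*Q_k^*)/x_k\quad\text{and}\quad(P_k^*+d_k^*Q_k^*)/y_k$$
are regular on $U$. If $a_{ik}=0$, they are the old $x_k',y_k'$. Suppose that $a=a_{ik}>0$. By (a), it suffices to show that each numerator vanishes on the zero divisor of its denominator. On these divisors $x_i'$, $y_i'$ and all the other main coordinates are nonzero.

With $\rho_l=x_l/y_l$, we have
$$\frac{P_k}{Q_k}=p_k\prod_{l<k}\rho_l^{a_{kl}}\prod_{l>k}\rho_l^{-a_{kl}}.$$
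This ratio equals $-c_k$ on $\{x_k=0\}$ and $-d_k$ on $\{y_k=0\}$. The map $R_i$ multiplies $\rho_i$ by
$$\kappa=\frac{P_i+d_iQ_i}{P_i+c_iQ_i},$$
which equals 1 where $Q_i=0$ and equals $\zeta_i$ where $P_i=0$.

Suppose $k>i$. Then $x_k$ occurs in $Q_i$ and $y_k$ occurs in $P_i$, and $P_k/Q_k$ is multiplied by $\kappa^a$. Its new values on the two divisors are
$$-c_k=-c_k^*\quad\text{and}\quad-d_k\zeta_i^{a}=-d_k^*.$$

Suppose $k<i$. Then $x_k$ occurs in $P_i$ and $y_k$ occurs in $Q_i$, and $P_k/Q_k$ is multiplied by $\kappa^{-a}$. Its new values are
$$-c_k\zeta_i^{-a}=-c_k^*\quad\text{and}\quad-d_k=-d_k^*.$$

In both cases the numerators vanish as required, which proves Claim 2.

Applied to the twist $(c^*,d^*)$, Claim 2 gives a morphism $U^*\to U$. Since $R_i$ is an involution, the two morphisms are inverse to each other. ■
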